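\documentclass[12pt]{amsart}

\usepackage{amssymb}

\advance\textheight1cm

\def\opn#1#2{\def#1{\operatorname{#2}}}
\opn\gp{gp} \opn\inte{int} \opn\sn{sn} \opn\fib{fib} \opn\Spec{Spec}
\opn\Perf{Perf} \opn\Ker{Ker} \opn\bb{b}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\Ncy{N^{\mathrm{cy}}}
\def\Kinv{K^{\mathrm{inv}}}
\def\THH{\mathit{THH}}
\def\HH{\mathit{HH}}
\def\TC{\mathit{TC}}
\def\cP{{\mathcal P}}
\def\cN{{\mathcal N}}
\def\cE{{\mathcal E}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[The dilation factor in the nilpotence conjecture]{The dilation factor
in the Nilpotence\\ Conjecture for toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an affine positive monoid $M$ we give an explicit bound beyond which every
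dilation annihilates $K_i(R[M])/K_i(R)$, for \emph{all} $i$ and \emph{all}
$K$-regular rings $R$ at once. For normal $M$ in characteristic 0 the best
possible bound is determined to within 1. We also prove Gubeladze's conjecture
on the module structure of these groups.
\end{abstract}

\maketitle

\section{The statement}\label{statement}

Let $R$ be an associative unital ring. Let $M$ be a commutative, cancellative,
torsion free monoid, written additively, whose only unit is $0$. A natural
number $c$ acts on $\tilde K_i(R[M])=K_i(R[M])/K_i(R)$ through the
\emph{dilation} $m\mapsto cm$, and this endomorphism is denoted by $c_*$. We
say that $R$ satisfies the \emph{nilpotence conjecture} if, for all such $M$,
all $i\in\ZZ$, all $x\in\tilde K_i(R[M])$ and all sequences $c_1,c_2,\ldots$ of
integers $\geq2$, one has $(c_1\cdots c_j)_*(x)=0$ for large $j$.

Gubeladze conjectured this for commutative regular rings. He proved it for
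fields of characteristic 0 \cite{G1,G2} and then for regular $\QQ$-algebras
\cite{G3}. Corti\~nas, Haesemeyer, Walker and Weibel gave a second proof in
characteristic 0 \cite{C1} and treated regular rings containing a field
\cite{C2}. Their Theorem 0.1 in \cite{C3} covers all commutative regular
rings, commutative $C^*$-algebras, and certain $K$-regular rings that are flat
over a commutative regular ring. (A ring $R$ is \emph{$K$-regular} if
$\tilde K_i(R[\ZZ_+^r])=0$ for all $i$ and $r$.)

In these theorems the index $j$ depends on $x$. A later conjecture of Gubeladze
\cite[Conjecture 3.1]{G4} predicts, for finitely generated $M$ and regular
$R\supset\QQ$, a bound that depends only on $R$, $M$ and $i$. We show that
there is a bound depending on $M$ alone, in every characteristic.

From now on $M$ is nonzero and finitely generated, i.~e., it is an
\emph{affine positive} monoid. Put $L=\gp(M)$, $V=L\otimes\RR$, $C=\RR_+M$ and
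$d=\dim V$. For a face $F$ of $C$ put $M_F=M\cap F$, $L_F=\gp(M_F)$ and
$V_F=L_F\otimes\RR$, and let $\inte F$ be the relative interior. Let
$\gamma(M)$ be the least natural number $\gamma$ such that, for all faces
$F\neq0$ and all $e\in L_F\cap\inte F$,
\begin{equation}\label{gamma}
\begin{gathered}
L_F\cap(\gamma e+F)\subset M,\quad\text{and}\\
\gamma e\ \text{is a sum of elements of $M$ that generate the group $L_F$.}
\end{gathered}
\end{equation}
Such numbers exist. Indeed, $w_F+(L_F\cap F)\subset M$ for some $w_F\in M_F$
\cite[Proposition 2.33]{BG}. If $x$ is the sum of $w_F$ and a set of generators
of $M_F$, then (\ref{gamma}) holds as soon as $\gamma e-x\in F$. For large
$\gamma$ this is true for all $e$, because the integral forms defining the
facets of $F$ are $\geq1$ on $e$.

\begin{theorem}\label{main}
For an associative ring $R$ the following are equivalent.
\begin{itemize}
\item[(a)] $R$ is $K$-regular.
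\item[(b)] $R$ satisfies the nilpotence conjecture.
\item[(c)] For every affine positive monoid $M$, every $i\in\ZZ$ and every
$$
c\geq10(d+1)\bigl(d+4\gamma(M)\bigr)
$$
the endomorphism $c_*$ of $\tilde K_i(R[M])$ is zero.
\end{itemize}
\end{theorem}

For normal $M$, that is, $M=C\cap L$, the size of the best bound is governed by
a simpler number. Let $\nu(M)$ be the least natural number $\nu$ such that, for
all faces $F\neq0$ and all $m\in M\cap\inte F$, the element $\nu m$ is a sum of
elements of $M$ that span the vector space $V_F$.

\begin{theorem}\label{sharp}
Let $M$ be normal and let $R$ be $K$-regular.
\begin{itemize}
\item[(a)] If $c\geq100\,d^2\nu(M)$ then $c_*=0$ on $\tilde K_i(R[M])$ for all $i$.
\item[(b)] If $R$ is a $\QQ$-algebra, the same holds for all $c>\nu(M)$.
\item[(c)] If $R$ is a nonzero commutative $\QQ$-algebra and $c<\nu(M)$, then
$c_*\neq0$ on $\tilde K_i(R[M])$ for some $i<d$.
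\end{itemize}
\end{theorem}

So over a field of characteristic 0 the best bound is $\nu(M)$ or $\nu(M)+1$.
The monoid generated by $(n,0)$, $(1,1)$, $(0,n)$ has $\nu=n$, and therefore no
bound in terms of $d$ alone exists. Its best bound is $n$, because the dilation
by $n$ factors through $\ZZ_+^2$. We do not know whether the value $\nu(M)+1$
ever occurs, nor whether the factor $d^2$ in (a) can be removed.

The third result contains all of \cite[Conjecture 3.1]{G4}, which is verified
there for $i=0$. The seminormalization of $M$ is
$\sn(M)=\bigcup_F(L_F\cap\inte F)$.

\begin{theorem}\label{module}
Let $R$ be a commutative $K$-regular $\QQ$-algebra, for instance a regular one.
Then each $\tilde K_i(R[M])$ is a graded $R[M]$-module, with degrees in
$\sn(M)\setminus\{0\}$, such that:
\begin{itemize}
\item[(a)] for every face $F\neq0$ there is $m_F\in L_F\cap\inte F$ such that
all components with degree in $m_F+F$ vanish;
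\item[(b)] $c_*$ multiplies degrees by $c$;
\item[(c)] $c_*(m\cdot x)=(cm)\cdot c_*(x)$ for $m\in M$;
\item[(d)] the module is generated by finitely many of its homogeneous
components, and it is finitely generated if $R$ is a number field.
\end{itemize}
\end{theorem}

Sections \ref{nerve} and \ref{descent} reduce these theorems to a comparison of
the cyclic nerve of $M$ with a family of tori. This strategy and these tori come
from \cite{C1,C2,C3}. The descent theorem of Land and Tamme \cite{LT} is what
lets us apply it to every $K$-regular ring. The main new ingredient is in
Section \ref{rounding}: an explicit homotopy which shows that a single dilation
of the cyclic nerve factors through the tori.

\section{The cyclic nerve and the tori}\label{nerve}

We need a description of the cyclic nerve by lattice paths. For $x,y\in V$
write $x\leq y$ if $y-x\in C$, and $x\preceq y$ if $y-x\in M$. A \emph{path} is
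a right continuous function $f:\RR\to L$ with $f(t)\preceq f(t')$ for
$t\leq t'$. It has finitely many jumps on every bounded interval. Paths are
topologized by $L^1$-convergence on bounded intervals. By monotonicity this is
the same as convergence almost everywhere, or as convergence of distributions.

Let $m\in L_F\cap\inte F$. Denote by $P_m$ the space of paths with values in
$L_F$ such that $f(t+1)=f(t)+m$; it is empty if $m\notin M$. Put
$$
X_m=P_m/L_F,\qquad T_m=V_F/L_F,\qquad
\bb(f)=\int_0^1\bigl(f(t)-tm\bigr)\,dt\in V_F .
$$
The circle $\TT=\RR/\ZZ$ acts on $X_m$ by shifts of $t$, and on $T_m$ by
$z\mapsto z+tm$. For a prime $p$ define $\phi_p:X_m\to X_{pm}$ by
$f\mapsto f(p\,\cdot)$, and let $\phi_p:T_m\to T_{pm}$ be the identity. The
dilations $X_m\to X_{cm}$ and $T_m\to T_{cm}$ are $f\mapsto cf$ and
$z\mapsto cz$. The map $\bb:X_m\to T_m$ commutes with all these operations.

Thus $X=\coprod X_m$ and $T=\coprod T_m$, with $m\in\sn(M)$, are
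\emph{cyclotomic spaces}: they are $\TT$-spaces with maps $\phi_p$ into the
$C_p$-fixed points, equivariant for $\TT\cong\TT/C_p$. Their suspension spectra
are cyclotomic spectra in the sense of \cite{NS}. Let $Y=\bigoplus Y_m$ be the
cofiber of $\bb:\Sigma^\infty_+X\to\Sigma^\infty_+T$. We call $m$ the
\emph{weight}, and denote by $X^\circ$, $T^\circ$, $Y^\circ$ the parts with
weights in $\inte C$. Since $Y_0=0$,
\begin{equation}\label{Ysplit}
Y=\bigoplus_{F\neq0}Y^\circ(M_F)
\end{equation}
as cyclotomic spectra with dilations.

The realization $\Ncy(A)$ of the cyclic nerve of a commutative monoid $A$ is the
space of finite configurations on $\TT$ with labels in $A$. Labels add when
points collide, and the label $0$ can be erased. This space splits according to
the sum of the labels. Viewing labelled points as jumps gives a continuous
bijection from the finite complex $\Ncy(M)_m$ onto the Hausdorff space $X_m$.
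Hence $X=\Ncy(M)$, with its usual cyclotomic structure.

The formula for $\bb$ also defines maps $\Ncy(L)_m\to V/L$, $m\in L$. They are
homotopy equivalences, since $\Ncy(L)_m$ is the classifying space of $L$ and
$\bb$ is bijective on $\pi_1$. For $M=\ZZ_+$ and $m>0$ the space $P_m$ is
convex, with the jump times as coordinates. Taking products, we get
\begin{equation}\label{smooth}
\Ncy(\ZZ_+^a\times\ZZ^b)_m\xrightarrow{\ \simeq\ }\Ncy(\ZZ^{a+b})_m
\end{equation}
whenever the first $a$ coordinates of $m$ are positive.

Let $m\in L\cap\inte C$ and let $\Gamma\subset L$ be a subgroup. A
\emph{$\Gamma$-contraction} of $c$ in weight $m$ consists of a continuous map
$S:V\to P_{cm}$ and a homotopy $P_m\times[0,1]\to P_{cm}$ from $f\mapsto cf$ to
$S\circ\bb$. Both are required to turn translation by $x\in\Gamma$ into
translation by $cx$.

\begin{lemma}\label{filler}
\emph{(a)} If $c$ has a $\Gamma$-contraction in weight $m$ and $\Gamma$ has
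finite index, then the dilation $H_*(Y_m;\QQ)\to H_*(Y_{cm};\QQ)$ is zero.

\emph{(b)} If $c$ has $L$-contractions in all weights $m\in L\cap\inte C$ which
commute with the shifts of $t$ and with the $\phi_p$, then the dilation of
$Y^\circ$ by $c$ is null as a map of cyclotomic spectra.
\end{lemma}

\begin{proof}
Let $Z$ be the mapping cylinder of $\bb:P_m\to V$, with projection
$\pi:Z\to V$. The dilation is represented by the map of arrows
$$
(c,c\pi):(P_m\to Z)\longrightarrow(P_{cm}\to V).
$$
A contraction is an equivariant extension $H:Z\to P_{cm}$ of $f\mapsto cf$. The
maps $c\pi$ and $\bb H$ agree on $P_m$, so the linear homotopy between them is
constant on $P_m$. It is equivariant, because all groups act on $V$ by
translations. Hence $(c,c\pi)$ is equivariantly homotopic to $(c,\bb H)$. The
latter factors through the identity arrow of $P_{cm}$, whose cofiber is zero.

In case (b), divide by $L$. All the maps and homotopies then are maps and
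homotopies of cyclotomic spaces, and the claim follows. In case (a), divide the
source by $\Gamma$ and the target by $L$. It remains to note that the finite
covering $(Z/\Gamma,P_m/\Gamma)\to(Z/L,X_m)$ is surjective on rational homology.
\end{proof}

\section{Descent to the cyclic nerve}\label{descent}

Next we need to express the $K$-groups through $Y$. We use two known results.

(I) Let $\Kinv$ be the fiber of the cyclotomic trace from nonconnective
$K$-theory to integral $\TC$. It is a localizing invariant, and it is
\emph{truncating}: $\Kinv(A)\simeq\Kinv(\pi_0A)$ for every connective ring
spectrum $A$; see \cite{DGM} and \cite[\S3]{LT}. Every truncating invariant,
evaluated on perfect complexes, satisfies cdh descent \cite[Appendix A]{LT}. In
particular, on noetherian schemes it has the Mayer--Vietoris property for open
covers and for abstract blow-up squares, and hence for closed covers.

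(II) For a pointed monoid $A$, let $R[A]$ be the monoid ring with the base point
identified with $0$, and let $\cN(A)$ be the suspension spectrum of the pointed
cyclic nerve. Then $\THH(R[A])\simeq\THH(R)\otimes\cN(A)$ as cyclotomic spectra,
naturally in $A$; see \cite[Theorem 7.1]{HM} and \cite[\S3]{S}. Unpointed
monoids are given a disjoint base point.

\begin{proposition}\label{trace}
If $R$ is $K$-regular, there are isomorphisms
$$
\tilde K_i(R[M])\cong\pi_{i+1}\TC\bigl(\THH(R)\otimes Y\bigr)
$$
which commute with the dilations.
\end{proposition}

\begin{proof}
All limits are homotopy limits over finite posets. Call a subset $J$ of a poset
a \emph{sieve} if it contains the source of every arrow whose target it
contains. If a diagram vanishes outside a sieve $J$, its limit is the limit over
$J$. If, in addition, $J$ is contractible and the arrows in $J$ go to
equivalences, the limit is the value at any point of $J$.

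The dilations are natural endomorphisms of pointed commutative monoids, so they
commute with all the constructions below. Let $E$ be a functor from such monoids
to spectra which vanishes on the zero monoid. We apply this to $\cN$, and to
$K$, $\TC$ and $\Kinv$ of $R[-]$.

\medskip\noindent\emph{Step 1. Faces.} For $F'\subset F$ there is a projection
$M_F\to M_{F'}$ which sends the elements outside $F'$ to the base point. Put
$$
E^\circ(M)=\fib\bigl(E(M)\to\lim_{F\neq C}E(M_F)\bigr).
$$
The composites $M\to M_F\to M$ give idempotents $\varepsilon_F$ on $\pi_*E(M)$,
with $\varepsilon_C=1$ and
$\varepsilon_F\varepsilon_{F'}=\varepsilon_{F\cap F'}$. By M\"obius inversion
there are subgroups $G_F$ such that
$\pi_*E(M_F)=\bigoplus_{F'\subset F}G_{F'}$ for all $F$. The diagram formed by
the summands $G_{F'}$ is coinduced from the point $F'$, so it has no higher
limits. Therefore $\pi_*E^\circ(M)=G_C$, and likewise $\pi_*E^\circ(M_F)=G_F$.
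In particular,
$$
\tilde K_i(R[M])=\bigoplus_{F\neq0}\pi_iK^\circ(M_F).
$$
By (\ref{Ysplit}) it suffices to show that $\Sigma K^\circ(M)$ is
$\TC(\THH(R)\otimes Y^\circ)$.

\medskip\noindent\emph{Step 2. A resolution.} Choose a unimodular fan $\Delta$
which subdivides the dual cone $C^\vee$. For $\sigma,\tau\in\Delta$ let
$A_{\sigma,\tau}$ be $L\cap\sigma^\vee\cap\tau^\perp$ if $\tau\subset\sigma$,
and the zero monoid otherwise. There are the usual maps
$A_{\sigma,\tau}\to A_{\sigma',\tau'}$ for $\sigma'\subset\sigma$ and
$\tau\subset\tau'$. Put
$$
E^\circ(\sigma)=\fib\bigl(E(A_{\sigma,0})\to\lim_{\tau\neq0}E(A_{\sigma,\tau})\bigr),
\qquad E^\circ(\Delta)=\lim_\sigma E^\circ(\sigma).
$$
The maps $M_{C\cap\tau^\perp}\to A_{\sigma,\tau}$ induce
$E^\circ(M)\to E^\circ(\Delta)$. We claim that this is an equivalence for
$E=\Kinv(R[-])$.

The functor $\cE(-)=\Kinv(-\otimes_{\mathbb S}\Perf(R))$ is a truncating
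invariant, and $\cE(\ZZ[A])\simeq\Kinv(R[A])$ by (I). Let $U=\Spec\ZZ[M]$, let
$Z$ be the toric $\ZZ$-scheme of $\Delta$, and let $\partial U$ and $\partial Z$
be the complements of the torus $\Spec\ZZ[L]$. The orbit closure
$Z_\tau\subset Z$ is covered by the open sets $\Spec\ZZ[A_{\sigma,\tau}]$, so
$\cE(Z_\tau)=\lim_\sigma E(A_{\sigma,\tau})$. An intersection of orbit closures
is an orbit closure or is empty. Hence Mayer--Vietoris for closed covers gives,
by induction,
$$
\cE(\partial Z)=\lim_{\tau\neq0}\cE(Z_\tau),\qquad
\cE(\partial U)=\lim_{F\neq C}E(M_F).
$$
So our map is the one from $\fib(\cE(U)\to\cE(\partial U))$ to
$\fib(\cE(Z)\to\cE(\partial Z))$. It is an equivalence by (I), since $Z\to U$ is
proper and is an isomorphism over the torus. Consequently
\begin{equation}\label{fibers}
\fib\bigl(K^\circ(M)\to K^\circ(\Delta)\bigr)\simeq
\fib\bigl(\TC^\circ(M)\to\TC^\circ(\Delta)\bigr).
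\end{equation}

\medskip\noindent\emph{Step 3. Limits over the fan.} For $m\in L$ let
$\Delta_m$ be the set of cones $\sigma$ such that $m>0$ on
$\sigma\setminus\{0\}$. Suppose that a diagram $\sigma\mapsto D(\sigma)$
vanishes off $\Delta_m$, and that $D(\sigma)\to D(0)$ is an equivalence for
$\sigma\in\Delta_m$. Then
\begin{equation}\label{fan}
\lim D\simeq D(0)\ \text{ if }m\in\inte C,\qquad\lim D=0\ \text{ otherwise.}
\end{equation}
Indeed, the cofiber of the map from $D$ to the constant diagram $D(0)$ is equal
to $D(0)$ on the sieve $J=\Delta\setminus\Delta_m$ and vanishes elsewhere. If
$m\in\inte C$, this sieve is empty. Otherwise we must show that it is
contractible. The fan triangulates a cross section $Q$ of $C^\vee$. Let $Q'$ be
the full subcomplex on the vertices where $m\leq0$. Discarding the other
vertices is a deformation retraction of $J$ onto the face poset of $Q'$.
Shrinking the barycentric coordinates of the other vertices to zero is a
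deformation retraction of the nonempty convex set $Q\cap\{m\leq0\}$ onto $Q'$.
This proves (\ref{fan}).

\medskip\noindent\emph{Step 4. The remaining terms.} By the Fundamental Theorem,
Laurent polynomial rings over $R$ are $K$-regular. So
$K(R[A_{\sigma,\tau}])\to K(R[A_{\sigma,\sigma}])$ is an equivalence for
$\tau\subset\sigma$. The nonzero faces of a cone $\sigma\neq0$ form a
contractible sieve, whence $K^\circ(\sigma)=0$. Now (\ref{fan}) with $m=0$ gives
$K^\circ(\Delta)=0$.

We compute $\cN^\circ$ weight by weight. For $m\in\sigma^\vee$, the weight $m$
part of $\cN(A_{\sigma,\tau})$ equals that of $\cN(A_{\sigma,0})$ if
$\tau\subset\sigma\cap m^\perp$, and it vanishes otherwise. For
$m\notin\sigma^\vee$ it always vanishes. Hence $\cN^\circ(\sigma)_m=0$ unless
$\sigma\in\Delta_m$. For $\sigma\in\Delta_m$ we have
$\cN^\circ(\sigma)_m\simeq\cN(L)_m$ by (\ref{smooth}). So (\ref{fan}) shows that
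$\cN^\circ(\Delta)\to\cN(L)$ is an equivalence onto the sum of the weights in
$\inte C$. Similarly, for $m\in M\setminus\inte C$ the proper faces containing
$m$ form a contractible sieve. So $\cN^\circ(M)\to\cN(M)$ is an equivalence onto
the sum of the weights in $\inte C$.

The projections onto these weights are cyclotomic maps. Together with $\bb$,
they identify $\cN^\circ(M)\to\cN^\circ(\Delta)$ with
$\Sigma^\infty_+X^\circ\to\Sigma^\infty_+T^\circ$. The functor
$\TC(\THH(R)\otimes-)$ is exact. Hence, by (II), the right hand side of
(\ref{fibers}) is $\Sigma^{-1}\TC(\THH(R)\otimes Y^\circ)$. The left hand side
is $K^\circ(M)$.
\end{proof}

In characteristic 0 this takes a more concrete form. Fix a homomorphism
$\deg:L\to\ZZ$ which is positive on $M\setminus\{0\}$. It induces maps
$X_m\to T_m\to\RR/\ZZ$. For $m\neq0$ let $Y'_m$ be defined like $Y_m$, using the
fibers of these maps over one point. Let $W_m$ be the image of $H_*(Y'_m;\QQ)$
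in $H_*(Y_m;\QQ)$. It does not depend on the point, because $\TT$ acts
transitively on the base. The dilations preserve $W=\bigoplus W_m$. Put
$\bar H_*=H_*(Y;\QQ)/W$, and let $B$ be the operator of degree 1 given by the
circle action.

\begin{lemma}\label{rational}
The projection $\Ker B\to\bar H_*$ is bijective. For a $K$-regular
$\QQ$-algebra $R$ there are isomorphisms
$$
\tilde K_i(R[M])\cong\bigoplus_{j+l=i+1}\HH_j(R/\QQ)\otimes_\QQ\bar H_l,
$$
under which $c_*$ is induced by the dilation of $\bar H_*$.
\end{lemma}

\begin{proof}
With $n=\deg m$ we have $Y_m=\TT_+\wedge_{C_n}Y'_m$. Hence
$H_*(Y_m;\QQ)=H_*(\TT)\otimes W_m$. So $\QQ\otimes Y$ is the induced
$\TT$-spectrum $\TT_+\wedge W$, and $\THH(R)\otimes Y$ is induced from
$Q=\THH(R)\otimes W$. An induced spectrum $\TT_+\wedge Q$ is coinduced from
$\Sigma Q$. Therefore the homotopy groups of its homotopy fixed points map
isomorphically onto $B(\pi_*Q)=\Ker B$, which is a complement of $\pi_*Q$ in
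$\pi_*(\TT_+\wedge Q)$. For $R=\QQ$ this is the first claim.

The $C_p$-Tate constructions of a rational spectrum vanish. By the formula for
$\TC$ in \cite[Corollary 1.5]{NS}, the spectrum $\TC(\THH(R)\otimes Y)$ is thus
$(\THH(R)\otimes Y)^{h\TT}$. Its homotopy groups map isomorphically onto the
quotient of $\HH_*(R/\QQ)\otimes H_*(Y;\QQ)$ by $\HH_*(R/\QQ)\otimes W$, and
this map commutes with the dilations. Now apply Proposition \ref{trace}.
\end{proof}

\section{Rounding}\label{rounding}

We also need a continuous way to replace points of $V$ by lattice paths. The
following is the Freudenthal--Kuhn triangulation in coordinates. Suppose
$a_1,\ldots,a_r\in M$ span $V$. Let $\Gamma$ be the group they generate and let
$w$ be their sum. The surjection $\ZZ^r\to\Gamma$ splits, so there are linear
forms $\xi_n$, integral on $\Gamma$, such that $z=\sum\xi_n(z)a_n$ for all
$z\in V$. Put
$$
\langle z,\theta\rangle=\sum_n\lfloor\xi_n(z)+\theta\rfloor\,a_n .
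$$
Then $\theta\mapsto\langle z,\theta\rangle$ is a path which depends continuously
on $z$. It satisfies $\langle z+x,\theta\rangle=\langle z,\theta\rangle+x$ for
$x\in\Gamma$, and
\begin{equation}\label{error}
z+(\theta-1)w\leq\langle z,\theta\rangle\leq z+\theta w .
\end{equation}

For the rest of the section fix a primitive vector $e\in L\cap\inte C$ and a
natural number $\gamma$ satisfying (\ref{gamma}) for $F=C$. Choose the $a_n$ so
that $\Gamma=L$ and $w=\gamma e$. Recall that a lattice vector $\geq\gamma e$
lies in $M$.

To treat all multiples of $e$ together we rescale time. Let $\cP_k$ be the space
of paths with $f(t+k)=f(t)+ke$, and let $\cP=\bigcup_{k\geq1}\cP_k$. For
$f\in\cP$ let $\bb(f)$ be the mean value of the periodic function $f(t)-te$. The
substitution
\begin{equation}\label{subst}
f\longmapsto x+f(\cdot+t_0),\qquad x\in L,\quad t_0\in\RR,
\end{equation}
adds $x+t_0e$ to $\bb(f)$.

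An \emph{invariant} is a real function of $f\in\cP$ which is unchanged by
(\ref{subst}) and is continuous on each $\cP_k$. A \emph{rule of speed $q$}
assigns to each $f\in\cP$ a function $g:\RR\to V$, continuously on each $\cP_k$,
in such a way that (\ref{subst}) replaces $g$ by $qx+g(\cdot+t_0)$. For
$f\in\cP_k$ this forces $g(t+k)=g(t)+qke$. We use two kinds of rules.
\begin{itemize}
\item In a \emph{lattice rule} every $g$ is a path.
\item In a \emph{real rule of slope $v$} every $g$ is continuous and satisfies
$g(t')-g(t)\geq v(t'-t)e$ for $t'\geq t$. These rules carry the topology of
locally uniform convergence.
\end{itemize}
Homotopies of lattice rules are taken through lattice rules of the same speed,
and are continuous on each $\cP_k\times[0,1]$. A sum of lattice rules is a
lattice rule, and the speeds add.

Choose a homomorphism $\chi:L\to\ZZ$ with $\chi(e)=1$. The \emph{clock} of $f$
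is $\kappa(t)=\chi(\bb(f))+t$. Modulo $\ZZ$, the substitution (\ref{subst}) only
shifts it by $t_0$. Put $h=1/5$, and let $t^-$ be the largest number $\leq t$
with $\kappa(t^-)\in h\ZZ$. For a real rule $u$ of slope $v\geq15\gamma$ define
$$
[u](t)=\bigl\langle u(t^-),(t-t^-)/h\bigr\rangle .
$$
By (\ref{error}),
\begin{equation}\label{round}
\begin{gathered}
u(t^-)-\gamma e\leq[u](t)\leq u(t^-)+\gamma e,\\
[u](t+h)-[u](t)\geq(vh-\gamma)e .
\end{gathered}
\end{equation}
The jump of $[u]$ at a point $t=t^-$ is $\geq(vh-2\gamma)e\geq\gamma e$, so it
lies in $M$. Hence $[u]$ is a lattice rule of the same speed as $u$, and it
depends continuously on $u$.

Normalize the linear forms $\lambda\geq0$ defining the facets of $C$ by
$\lambda(e)=1$. As in Auerbach's lemma, choose $\mu_1,\ldots,\mu_d$ among them
with the largest absolute value of the determinant. By Cramer's rule every
$\lambda$ is a combination of the $\mu_j$ with coefficients in $[-1,1]$. Attach
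to $f$ the periodic functions
$$
\varphi_0(t)=\lfloor\kappa(t)\rfloor-\kappa(t),\qquad
\varphi_j(t)=\mu_j\bigl(f(t)-te-\bb(f)\bigr),\quad1\leq j\leq d .
$$
The substitution (\ref{subst}) shifts them by $t_0$, and all the functions
$\varphi_j(t)+t$ are nondecreasing. Because of this monotonicity,
$L^1$-convergence of $\varphi_j$ implies convergence of its supremum and
infimum. So $\sup\varphi_j$ and $\inf\varphi_j$ are invariants. Put
$$
\rho_j=\sup\varphi_j-\inf\varphi_j,\qquad\rho=\max(\rho_0,\ldots,\rho_d).
$$
Then $\rho\geq\rho_0=1$. Evaluating each $\lambda$ we obtain
\begin{equation}\label{deviation}
f(t')-f(t)\geq(t'-t-d\rho)\,e\quad\text{for all }t,t'.
\end{equation}

To pass from a path to a rounded one we have to cut the time axis, and the cuts
must respect (\ref{subst}). The functions $\varphi_j$ tell us where to cut.

\begin{lemma}\label{switch}
Let $g$ be a lattice rule, $\eta>0$ an invariant and $v\geq15\gamma$ a number.
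Assume that $g(t+\eta)-g(t)\geq v\eta e$ for all $f$ and $t$. Then
$$
u(t)=\frac1\eta\int_{t+2h}^{t+2h+\eta}g
$$
is a real rule of slope $v$. Let $0\leq j\leq d$, and let $\beta$ be an
invariant with values in $[0,1]$. Assume that $\rho_j>3h+\eta$ on the closure
of $\{\beta>0\}$ in each $\cP_k$. Then $g$ is homotopic to a lattice rule which
coincides with $[u]$ for all $f$ with $\beta=1$.
\end{lemma}

\begin{proof}
The derivative of $u$ is $\geq ve$ almost everywhere, which gives the first
claim. Put $g'=[u]$ and $\delta=3h+\eta$. We have
$g(t+2h)\leq u(t)\leq g(t+2h+\eta)$ and $vh\geq3\gamma$. So (\ref{round}) yields
\begin{align*}
g'(t)&\geq u(t-h)-\gamma e\geq u(t-2h)+2\gamma e\geq g(t)+2\gamma e,\\
g'(t)&\leq u(t)+\gamma e\leq u(t+h)-2\gamma e\leq g(t+\delta)-2\gamma e .
\end{align*}
Therefore
\begin{equation}\label{interleave}
g(t)\preceq g'(t)\preceq g(t+\delta).
\end{equation}

Suppose $\rho_j>\delta$ and write $\varphi=\varphi_j$. For $s\in[0,1]$ put
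$$
\ell=(1-s)(\sup\varphi+1)+s(\inf\varphi-\delta-1).
$$
Let $\omega(t)$ and $\omega'(t)$ be the points of $[0,1]$ nearest to
$\ell-\varphi(t)$ and to $\varphi(t)-\ell-\delta$, respectively. The sets
$\{\omega>0\}$ and $\{\omega'>0\}$ are disjoint. Since $\rho_j>\delta$, their
union contains an interval, so the mean value $a$ of $\omega+\omega'$ is
positive.

Let $G$ be the function on this union which equals $g$ on the first set and $g'$
on the second. We claim that $G(t)\preceq G(t')$ for $t<t'$. This is clear from
(\ref{interleave}), except when $\omega'(t)>0$ and $\omega(t')>0$. In that case
$t'-t\geq\varphi(t)-\varphi(t')>\delta$, and so
$g'(t)\preceq g(t+\delta)\preceq g(t')$.

Let $\psi$ be the primitive of $(\omega+\omega')/a$ for which the periodic
function $\psi(t)-t$ has mean value $0$. It is a nondecreasing surjection
$\RR\to\RR$. By the claim there is a unique path $H_s$ with $H_s(\psi(t))=G(t)$
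for almost all $t$ in the domain of $G$. For every continuous function $\zeta$
with compact support,
$$
\int H_s\,\zeta=\frac1a\int(\omega g+\omega'g')\,(\zeta\circ\psi).
$$
Hence $H_s$ depends continuously on $(f,s)$. The construction commutes with
(\ref{subst}). For $s=0$ we have $\omega=1$ and $\omega'=0$, so $H_0=g$.
Similarly $H_1=g'$. The required homotopy is $H_{s\beta}$ where $\rho_j>\delta$,
and it is constantly $g$ where $\beta=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

\emph{(a) implies (c).} The rank of $M_F$ is at most $d$, and
$\gamma=\gamma(M)$ satisfies (\ref{gamma}) on every face. By Proposition
\ref{trace} and (\ref{Ysplit}) it is therefore enough to verify the hypothesis
of Lemma \ref{filler}(b). The maps $\phi_p$ preserve the rays of weights, so we
can fix a primitive vector $e$ as in Section \ref{rounding} and consider only
the weights $ke$. Put
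$$
q=10(d+4\gamma),\qquad\text{so that }c\geq(d+1)q .
$$
We deform the lattice rule $cf$ in three steps.

First consider the invariant $\eta=2d\rho/q$, which is $\leq\rho/5$, and the
lattice rule
$$
g(t)=\sum_{n=0}^{q-1}f(t+n\eta).
$$
Shrinking $\eta$ to $0$ shows that $g$ is homotopic to $qf$. By
(\ref{deviation}),
$$
g(t+\eta)-g(t)=f(t+q\eta)-f(t)\geq(q\eta-d\rho)e=\tfrac q2\eta e .
$$
So Lemma \ref{switch} applies with $v=q/2\geq20\gamma$. Since $\rho\geq1$, we
have $3h+\eta\leq\frac45\rho$. For each $j=0,\ldots,d$ we can therefore use the
invariant $\beta_j=\max(0,\,10\rho_j/\rho-9)$. This gives lattice rules
$g_0,\ldots,g_d$, each homotopic to $qf$. For every $f$ at least one $\beta_j$
equals $1$. The corresponding path $g_j$ is $[u]$, and by (\ref{round}) it
satisfies $g_j(t+h)-g_j(t)\geq3\gamma e$.

Second, $cf$ is homotopic to the lattice rule
$$
g^*=g_0+\cdots+g_d+\bigl(c-(d+1)q\bigr)f .
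$$
All the summands are nondecreasing, so $g^*(t+h)-g^*(t)\geq3\gamma e=15\gamma he$
for every $f$. Apply Lemma \ref{switch} to $g^*$ with $\eta=h$, $v=15\gamma$,
$j=0$ and $\beta=1$. This is allowed because $4h<1=\rho_0$. We find that $g^*$
is homotopic to $[u^*]$ for a real rule $u^*$ of speed $c$ and slope $15\gamma$.

Third, $u^{**}(t)=c\,(\bb(f)+te)$ is also a real rule of speed $c$ and slope
$15\gamma$. Such rules form a convex set, so $[u^*]$ is homotopic to $[u^{**}]$.
The clock and $u^{**}$ depend only on $z=\bb(f)$, and their formulas make sense
for every $z\in V$. Thus $[u^{**}]=S(\bb(f))$, where $S$ is a continuous map
from $V$ to paths with $S(z+x+t_0e)=cx+S(z)(\cdot+t_0)$.

The rescaling $f\mapsto f(k\,\cdot)$ identifies $\cP_k$ with $P_{ke}$ and
preserves $\bb$. Rescaling the values of our rules in the same way, we obtain an
$L$-contraction of $c$ in weight $ke$ which commutes with the shifts. The map
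$\phi_p$ corresponds to the inclusion $\cP_k\subset\cP_{pk}$, and neither the
rules nor $S$ depend on $k$. So these contractions commute with the $\phi_p$, as
required.

\emph{(c) implies (b).} A monoid as in the conjecture is the filtered union of
its finitely generated submonoids, and $K$-theory preserves filtered colimits.

\emph{(b) implies (a).} Let $M=\ZZ_+^r$ and view $x\in\tilde K_i(R[M])$ as an
element of the kernel of $K_i(R[M])\to K_i(R)$. Over the image of the dilation
by $c$, the ring $R[M]$ has a basis of $c^r$ central elements. So $c_*$ followed
by the transfer is multiplication by $c^r$. Applying (b) to the constant
sequences $2$ and $3$, we see that $x$ is killed by a power of $2$ and by a
power of $3$. Hence $x=0$. \qed

\section{Proof of Theorems \ref{sharp} and \ref{module}}\label{proof2}

Write $\nu=\nu(M)$. We begin with Theorem \ref{sharp}, so $M$ is normal and the
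orders $\leq$ and $\preceq$ agree on $L$.

\medskip\noindent\emph{Part (a).} Let $e\in L_F\cap\inte F$. Choose a basis
$b_1,\ldots,b_r$ of $V_F$ among the summands in a decomposition of $\nu e$. For
each $n$, take a lattice point $a_n$ of $\sum_{l\leq n}[0,1]\,b_l$ with the
least positive $b_n$-coordinate. The $a_n$ form a basis of $L_F$, and
$0\leq a_n\leq\nu e$. Hence $d\nu e-\sum a_n\in M$, and $d\nu$ satisfies
(\ref{gamma}). So $\gamma(M)\leq d\nu$. Now use Theorem \ref{main} and the
inequality $10(d+1)(d+4d\nu)\leq100\,d^2\nu$.

\medskip\noindent\emph{Part (b).} Let $c\geq\nu+1$ and $m\neq0$. Passing to a
face, we may assume $m\in\inte C$. Write $\nu m=a_1+\cdots+a_r$, where the
$a_n\in M$ span $V$, and define $\Gamma$ and $\langle z,\theta\rangle$ as at the
beginning of Section \ref{rounding}. By Lemmas \ref{filler}(a) and
\ref{rational} it is enough to find a $\Gamma$-contraction in weight $m$. It
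need not commute with the shifts.

For $f\in P_m$ put
$$
g(t)=\sum_{n=0}^{c-1}f(t+n/c),\qquad z=c\bb(f)+cm/2 .
$$
Then $f\mapsto g$ is homotopic to $f\mapsto cf$. We have $g(t+1/c)=g(t)+m$, and
the mean value of $g$ on $[t,t+1/c]$ is $z+ctm$. Choose $\varepsilon\in(0,1)$ so
small that every lattice vector $\geq-c\varepsilon m$ lies in $C$. Put
$y(t)=\langle z+\nu m,t\rangle$. For $t,t'\in[0,\varepsilon]$, monotonicity and
(\ref{error}) give
$$
z-m\leq g(t)\leq z+c\varepsilon m,\qquad
z\leq y(t')\leq z+\nu m+\nu\varepsilon m .
$$
So the lattice vectors $y(t')-g(t)$ and $g(t)+cm-y(t')$ are both
$\geq-c\varepsilon m$. Therefore
\begin{equation}\label{joinable}
g(t)\preceq y(t')\preceq g(t)+cm .
\end{equation}

An element of $P_{cm}$ is the same as a nondecreasing right continuous function
$[0,1)\to L$ whose last value is $\preceq$ its first value plus $cm$. In these
terms, deform $g(t)$ to $g(\varepsilon t)$ through the functions $g(st)$. Then,
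as $s$ decreases from $1$ to $0$, take the function equal to $g(\varepsilon t)$
for $t<s$ and to $y(\varepsilon t)$ for $t\geq s$. By (\ref{joinable}) all of
these lie in $P_{cm}$. The last one is $y(\varepsilon t)$. It depends only on
$\bb(f)$, and it defines an element of $P_{cm}$ for every value of $z$, since
$y(1)=y(0)+\nu m$. Every step is $\Gamma$-equivariant, so we have a
$\Gamma$-contraction.

\medskip\noindent\emph{Part (c).} The obstruction is the failure of a top
differential form on the torus to be a K\"ahler form. Obstructions of this kind
are used in \cite{HW} to disprove $K$-regularity.

Since $c<\nu$, there are a face $F$, of dimension $r\geq1$, and an element
$m\in M\cap\inte F$ such that no decomposition of $cm$ in $M$ spans $V_F$. A
simplex $(a_0,\ldots,a_n)$ of $X_{cm}$ is mapped by $\bb$ into a translate of
the subtorus tangent to the span of the $a_l$. So $X_{cm}\to T_{cm}$ is not
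surjective, and it is zero on $H_r$. Hence the fundamental class $[T_{cm}]$ has
nonzero image in $H_r(Y_{cm};\QQ)$. This image lies in $\Ker B$, because
$H_{r+1}(T_{cm})=0$. The dilation sends $[T_m]$ to $c^r[T_{cm}]$, so by Lemma
\ref{rational} it is nonzero on $\bar H_r$. As $\HH_0(R/\QQ)=R\neq0$, the same
lemma shows that $c_*\neq0$ on $\tilde K_{r-1}(R[M])$. \qed

\medskip
We turn to Theorem \ref{module}, where $M$ need not be normal. The argument is
in the spirit of the comparison of Hochschild homology with Danilov's
differentials in \cite{C1}.

Let $a\in M$ act on $X$ and $T$ through the maps
$$
X_m\to X_{m+a},\ \ f(t)\mapsto f(t)+\lfloor t\rfloor a,\qquad
T_m\to T_{m+a},\ \ z\mapsto z-a/2 .
$$
This action commutes with $\bb$, and the dilation by $c$ turns the action of $a$
into that of $ca$. It sends each fiber of $\deg$ into a fiber of $\deg$, so it
preserves $W$. Thus $H_l(Y;\QQ)$ and $\bar H_l$ are graded $\QQ[M]$-modules with
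degrees in $\sn(M)\setminus\{0\}$. Each $\HH_j(R/\QQ)$ is an $R$-module, so
Lemma \ref{rational} makes $\tilde K_i(R[M])$ a graded $R[M]$-module satisfying
(b) and (c).

The module $H_l(X;\QQ)=\HH_l(\QQ[M]/\QQ)$ is finitely generated. So is
$H_l(T;\QQ)$, being a submodule of $\QQ[C\cap L]\otimes\Lambda^lL$. By the long
exact sequence, $H_l(Y;\QQ)$ and $\bar H_l$ are finitely generated. Only the
indices $l\leq i+1$ contribute to $\tilde K_i(R[M])$, and for a number field
$\HH_*(R/\QQ)=R$. This proves (d).

For (a), note that $Y_m$ depends only on $M_F$ when $m\in F$. So we may assume
$F=C$. After inverting $M$, the map $H_l(X;\QQ)\to H_l(T;\QQ)$ becomes the
isomorphism $H_l(\Ncy(L);\QQ)\to\QQ[L]\otimes\Lambda^lL$ induced by $\bb$. Hence
the finitely generated module $\bigoplus_{l\leq i+1}\bar H_l$ is annihilated by
a single monomial $a\in M$. Let $m_1,\ldots,m_n$ be the degrees of a set of
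homogeneous generators, and fix $e\in L\cap\inte C$. Take for $m_C$ a multiple
of $e$ so large that $m_C-m_k-a\geq\gamma(M)e$ for all $k$. If
$m\in L\cap(m_C+C)$, then every $m-m_k$ lies in $a+M$ by (\ref{gamma}). So the
component of degree $m$ vanishes. \qed

\end{document}
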